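\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}

\begin{document}
\title{Logarithmic moments, orbit equivalence, and rigidity of Cartan actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

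\begin{abstract}
We show that isomorphism rigidity for Cartan actions of $\Z^d$, $d\ge2$, persists under orbit equivalences whose cocycles have only a finite logarithmic moment. Every such orbit equivalence is a conjugacy followed by a displacement along orbits. This covers maximal rank actions by toral automorphisms, the $\times p,\times q$ actions for primes $p,q$, and Ledrappier's shift, and it classifies these actions up to $L^\gamma$ orbit equivalence for every $\gamma>0$. The cocycles need not have a mean. We obtain their large scale linearity from a sharp isoperimetric inequality for the information carried by a finite piece of an orbit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the dynamical information that an orbit equivalence retains when its cocycles have heavy tails. Let $\alpha,\beta$ be free, ergodic, probability measure-preserving actions of $\Z^d$ on $X,Y$. An \emph{orbit equivalence} is a measure space isomorphism $\Phi\colon X\to Y$ taking orbits onto orbits. Its cocycles are defined by
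\[\Phi(\alpha^ax)=\beta^{c(a,x)}\Phi(x),\qquad \beta^w\Phi(x)=\Phi(\alpha^{c'(w,x)}x).\]
Any two such actions are orbit equivalent \cite{OW}. Following \cite{DKLT}, one calls $\Phi$ \emph{$\varphi$-integrable} if $\varphi(\|c(a,\cdot)\|)$ and $\varphi(\|c'(w,\cdot)\|)$ are integrable for all $a,w$. The choices $\varphi(t)=t^\gamma$ and $\varphi(t)=\log(1+t)$ give \emph{$L^\gamma$} and \emph{log-integrable} orbit equivalence. For $d=1$ the following is known.
\begin{itemize}
\item $L^1$ orbit equivalence implies conjugacy up to time reversal \cite{Bel}.
\item This fails for every sublinear $\varphi$ \cite{CJLT}, which answers negatively a rigidity question of Kerr and Li \cite{KL1}. In fact, all rank-one systems are $\varphi$-integrably orbit equivalent for such $\varphi$ \cite{CP}.
\item Log-integrable orbit equivalence preserves entropy \cite{KL2}, and the logarithm cannot be replaced by a smaller power of itself \cite{Cor}.
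\end{itemize}

For $d\ge2$ entropy is again preserved \cite{Aus,KL1}, but mixing can be lost even when the cocycles are bounded \cite{FF}. On the other hand, algebraic actions of higher rank have a rigidity property that single automorphisms lack. An action by automorphisms of a compact abelian group is \emph{irreducible} if every proper closed invariant subgroup is finite.

\begin{thm}[\cite{KS}; see also \cite{KSp,KKS,EL}]\label{T:known}
Let $d\ge2$. Every measurable conjugacy between irreducible, expansive, mixing actions of $\Z^d$ by automorphisms of compact abelian groups is almost everywhere affine.
\end{thm}

How far can conjugacy be weakened in this theorem? Kanigowski, Kunde, Vinhage and Wei \cite[\S1.2]{KKVW} raise this question for Kakutani equivalence, where the change of orbits is linear at large scales from the outset. We consider it for quantitative orbit equivalence below $L^1$, where there is no such linearity to start from. All the actions in Theorem \ref{T:known} have zero entropy, so entropy does not separate any two of them. We settle the question for actions of maximal rank, for every $\varphi$ down to the logarithm. Here are two consequences.

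\begin{thm}\label{T:tori}
Let $d\ge2$, and let $\alpha,\beta\colon\Z^d\to GL_{d+1}(\Z)$ be actions on $\mathbb T^{d+1}$ in which every nonzero element of $\Z^d$ acts ergodically. The following are equivalent:
\begin{enumerate}[(i)]
\item $\alpha$ and $\beta$ are log-integrably orbit equivalent;
\item they are $L^\gamma$ orbit equivalent for some $\gamma>0$;
\item $\alpha(\Z^d)$ and $\beta(\Z^d)$ are conjugate subgroups of $GL_{d+1}(\Z)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{T:pq}
For distinct primes $p,q$, let $\alpha_{p,q}$ be the $\times p,\times q$ action on the dual group of $\Z[1/pq]$. If $\alpha_{p,q}$ and $\alpha_{p',q'}$ are log-integrably orbit equivalent, then $\{p,q\}=\{p',q'\}$.
\end{thm}

The general setting is as follows. Let $\kk$ be a global field, and let $\mathcal S$ be a set of $d+1\ge3$ places containing the archimedean ones. Let $\kk_0,\dots,\kk_d$ be the completions, and normalize $|\cdot|_i$ to be the factor by which multiplication scales Haar measure on $\kk_i$. Let $U$ be a torsion-free subgroup of finite index in the $\mathcal S$-units, and let $\mathfrak a$ be a $U$-invariant subgroup of finite index in the $\mathcal S$-integers. We call the multiplication action of $U\cong\Z^d$ on the compact group
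\[X=(\kk_0\times\dots\times\kk_d)/\mathfrak a,\]
with Haar measure, a \emph{Cartan action of rank $d$}. It is essentially free, expansive and mixing. Ledrappier's shift is the example $\kk=\mathbb F_2(t)$, $\mathcal S=\{0,1,\infty\}$. By Dirichlet's unit theorem, $u\mapsto(\log|u|_i)_i$ identifies $U$ with a lattice in
\[\HH=\{a\in\R^{d+1}:a_0+\dots+a_d=0\}.\]
We always make this identification.

\begin{thm}\label{T:main}
Let $\alpha\colon U\curvearrowright X$ and $\beta\colon V\curvearrowright Y$ be Cartan actions of rank $d\ge2$, and let $\Phi\colon X\to Y$ be a log-integrable orbit equivalence. After reordering the places of $\beta$, we have $U=V$, and
\[\Phi(x)=\beta^{g(x)}\psi(x)\]
for a measurable $g\colon X\to V$ and a measure space isomorphism $\psi$ satisfying $\psi\alpha^a=\beta^a\psi$ for all $a\in U$. If both actions are irreducible, then $\psi$ is affine.
\end{thm}

We now describe the method. Observing an orbit on a suitably oriented simplex of size $R$ in $\HH$ gives about $R$ units of information. We show that simplices minimize information among sets of a given volume, and that they are the only near-minimizers among thick sets. An orbit equivalence cannot create information, except through the values of its cocycle, and a logarithmic moment makes that contribution negligible. So simplices go to simplices, and the cocycle is a permutation of coordinates up to a sublinear error.

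To make the error bounded, we reveal the digits of a point for the two actions alternately, reading each digit from the other action whenever possible. If the error fluctuated along a coordinate hyperplane, we would obtain a description of the point shorter than its entropy allows.

Some ingredients have antecedents. The geometry of the region determined by part of an orbit is familiar from \cite{BL,KS}. Recording the cocycle only on a sparse graph, so that it has small entropy, is an idea of Austin \cite{Aus}, developed by Kerr and Li \cite{KL1}. The covolume of $U$, which appears here as an isoperimetric constant, is related to entropy in a different way in \cite{KKR}. For near-minimizers we use the robust Freiman theorem of Shao and Xu \cite{SX}.

The proof uses maximal rank and the logarithmic moment. It does not decide the case of lower rank, nor that of cocycles which merely have finite Shannon entropy.

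The paper is organized as follows. Section \ref{S:reduction} states two results on the shape of the cocycle and deduces the theorems above from them. Section \ref{S:boxes} contains the counting estimates, and Sections \ref{S:first} and \ref{S:second} prove the two results. The purely combinatorial lemmas are in Appendix \ref{A:records}.

\section{Reduction of the main theorem: the large scale shape of the cocycle}\label{S:reduction}

\subsection{Setup and statement of the two reductions}

Fix the data of Theorem \ref{T:main}. We use $\Phi$ to regard both actions as defined on one probability space $(X,\mu)$, which then carries two group structures. For almost every $x$, the maps $c(\cdot,x)\colon U\to V$ and $c'(\cdot,x)\colon V\to U$ are inverse bijections. Constants $C$ depend only on the two actions.

Let $\A=\HH\cap\Z^{d+1}$, and normalize volume on $\HH$ so that $\covol\A=1$. We write $\|\cdot\|$ for the supremum norm, $B_r$ for its closed ball in $\HH$, $e_0,\dots,e_d$ for the standard basis, and $\one=(1,\dots,1)$. Inequalities between vectors, and the operations $\vee,\wedge$, are coordinatewise. For $b\in\R^{d+1}$ with $\Sigma b:=\sum_ib_i\ge0$, the set
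\[\Delta(b)=\{a\in\HH:a\le b\}\]
is a \emph{simplex of size} $\Sigma b$. Its volume is $(\Sigma b)^d/d!$, and the minimum of $a_i$ on it is $b_i-\Sigma b$. The \emph{hull} of a finite set is the smallest simplex containing it. The hull of $\{0,a\}$ has size $h(a)=\sum_i\max(a_i,0)$, and $h$ is a norm on $\HH$.

Fix bases of $U,V,\A$, and let $[y]_U,[y]_V,[y]_\A$ be the corresponding integer parts of $y\in\HH$.

\begin{thm}\label{T:first}
We have $\covol U=\covol V$. After reordering the places of $\beta$, there are a sequence of radii $r\to\infty$, positive numbers $\delta_r\to0$, and sets $\Omega_r\subseteq X$ with $\inf_r\mu(\Omega_r)>0$, such that for $x\in\Omega_r$,
\[\|c(a,x)-a\|\le\delta_rr\quad\text{for all but $\delta_rr^d$ points }a\in U\cap B_{r/\delta_r}.\]
\end{thm}

\begin{thm}\label{T:second}
In this situation there is a constant $M$ with the following property. For all $x\in\Omega_r$ outside a set of measure $o(1)$, there are $\theta\in\R$ and $y\in\HH$ such that
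\[\|c(a,x)-\theta a-y\|\le M\quad\text{for at least half of the points }a\in U\cap B_r.\]
\end{thm}

\subsection{Deduction of the main theorem and its applications}

\begin{proof}[Proof of Theorem \ref{T:main}]
Put $f(a,x)=c(a,x)-a$, a cocycle with values in $\HH$. The estimates of Theorems \ref{T:first} and \ref{T:second} hold together on a set of diameter comparable to $r$. Hence $\theta\to1$ uniformly in Theorem \ref{T:second}.

Let $Q_m\subseteq U$ be the cube of side $m$ in our basis, and tile $U$ by its translates. Fix $m$ and let $r\to\infty$. By Cauchy--Schwarz, among pairs $a,a'\in U\cap B_r$ in a common tile, a proportion at least $1/4-o(1)$ have both members satisfying the estimate of Theorem \ref{T:second}. For these pairs $\|f(a'-a,\alpha^ax)\|\le M':=4M+1$. Integrating over $x$ gives
\begin{equation}\label{E:tight}
\inf_m\frac1{|Q_m|^2}\sum_{a,a'\in Q_m}\mu\{\|f(a'-a,\cdot)\|\le M'\}>0.
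\end{equation}

We conclude by a standard argument (compare \cite{MS}). Let $U$ act on $X\times\HH$ by $(x,y)\mapsto(\alpha^ax,y+f(a,x))$. By \eqref{E:tight}, the ergodic averages of the indicator of $X\times B_{2M'}$ do not tend to zero in $L^2$. So there is a nonzero invariant $\xi\in L^2(X\times\HH)$. By ergodicity, $|\xi(x,y)|^2\,dy$ is a nonzero finite measure for almost every $x$. Let $g(x)\in\HH$ have as coordinates $1,\dots,d$ the least medians of the corresponding marginals. Then
\[c(a,x)=a+g(\alpha^ax)-g(x).\]

Composing $g$ with any character of $\HH/V$ gives an eigenfunction of $\alpha$. Since $\alpha$ is mixing, $g$ is constant modulo $V$, and $U\subseteq V$. The covolumes agree, so $U=V$. Subtracting a constant, we may assume that $g$ takes values in $V$. Now $\psi(x)=\beta^{-g(x)}x$ satisfies $\psi\alpha^a=\beta^a\psi$. It is a bijection of almost every orbit, and hence preserves $\mu$. The last assertion follows from Theorem \ref{T:known}.
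\end{proof}

\begin{proof}[Proof of Theorems \ref{T:tori} and \ref{T:pq}]
The actions in Theorem \ref{T:tori} are irreducible Cartan actions associated with totally real fields \cite[\S\S3--4]{KKS}. So (i) implies (iii) by Theorem \ref{T:main}. The implications from (iii) to (ii) and from (ii) to (i) are immediate.

For $\alpha_{p,q}$, the number $e^{h(a)}$ is the larger of the numerator and denominator of the unit $a=p^mq^n$. Thus $p,q$ are the only primes among these numbers. Since $h$ is invariant under permutations of coordinates, Theorem \ref{T:pq} follows from $U=V$.
\end{proof}

\section{Counting boxes}\label{S:boxes}

\subsection{Boxes for one action}

Put $\B(b)=\{z\in\prod_i\kk_i:|z_i|_i\le e^{-b_i}\text{ for all }i\}$. A \emph{box of shape $b$} is a translate of the image of $\B(b)$ in $X$. We say $\alpha$-box or $\beta$-box to specify the group structure.

\begin{lem}\label{L:boxes}
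For either action the following hold.
\begin{enumerate}[(i)]
\item The group element $a$ maps boxes of shape $b$ to boxes of shape $b-a$.
\item If $b\le b'$, a box of shape $b$ is covered by $Ce^{\Sigma b'-\Sigma b}$ boxes of shape $b'$.
\item If $\Sigma b\ge0$, then $X$ is covered by $Ce^{\Sigma b}$ boxes of shape $b$, and any such box has measure at most $Ce^{-\Sigma b}$.
\item If $\Sigma(b\wedge b')\ge0$, the intersection of boxes of shapes $b,b'$ is covered by $C$ boxes of shape $b\vee b'$.
\item If $\Sigma b'\ge0$ and $b'_i-\Sigma b'\ge b_i$ for some $i$, then for compact $E,E'\subseteq X$,
\[\mu(E\cap E')\le C\mu(E+\B(b))\,\mu(E'+\B(b')).\]
\end{enumerate}
\end{lem}

\begin{proof}
Parts (i) and (ii) can be checked in each local field. In (iii) and (iv), part (i) lets us assume that the shapes are at least $-C\one$. The sets $\B(b),\B(b')$ then lie in a fixed compact set, so only boundedly many elements of $\mathfrak a$ are involved. Both claims follow, since an intersection of translates of $\B(b)$ and $\B(b')$ in $\prod_i\kk_i$ lies in a translate of $\B(b\vee b')$.

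For (v), let $b''=b'-(\Sigma b')e_i$, so that $\Sigma b''=0$. Choose independently $z$ uniform in $\{z\in\kk_i:|z|_i\le e^{-b''_i}\}\subseteq\B(b)$ and $z'$ uniform in $\B(b')$. The sum $z+z'$ has bounded density and lies in $\B(b'')+\B(b'')$. By the reduction just used, its image in $X$ has density at most $C$. Hence
\[\mu(E\cap E')=\int\mathbb P(x+z\in E\cap E')\,d\mu(x)
\le\int_{E+\B(b)}\mathbb P\big(x+z+z'\in E'+\B(b')\big)\,d\mu(x),\]
and (v) follows.
\end{proof}

\begin{defn}
\emph{Free} subsets of $\A$ are defined recursively. Singletons are free. If $S,S'$ are free, and for some $i$ every point of the hull of $S'$ has strictly larger $i$th coordinate than every point of $S$, then $S\cup S'$ is free.

A sequence in $\Z^n$ is a \emph{record sequence} if for each term there is a coordinate in which it strictly exceeds all earlier terms. For a finite set $F$, let $\rec F$ be the greatest length of a record sequence in $F$.
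\end{defn}

The terms of a record sequence in $\A$ form a free set.

\begin{lem}\label{L:free}
Let $S$ be free and $\ell>0$. For $a\in S$, let $Q_a$ be a box of shape $b^a=\ell a+\frac{\ell}{d+1}\one$. Then
\[\mu\Big(\bigcap_{a\in S}Q_a\Big)\le\big(C|S|^{2d+2}e^{-\ell}\big)^{|S|}.\]
\end{lem}

\begin{proof}
If $S_1,S_2$ are joined as in the definition, then $b=\bigvee_{a\in S_1}b^a$ and $b'=\bigvee_{a\in S_2}b^a$ satisfy the hypothesis of Lemma \ref{L:boxes}(v). Applying it separates $S_1$ from $S_2$, at the price of a factor $C$ and of adding $\B(b^a)$ to each $Q_a$. After $|S|-1$ applications only singletons remain. A sum of at most $|S|$ copies of $\B(b^a)$ has measure at most $C|S|^{2d+2}e^{-\ell}$.
\end{proof}

\subsection{Reading one action from the other}

Let $\tau(t)$ be the largest of the numbers $\mu\{\|c(u,\cdot)\|>e^t\}$ and $\mu\{\|c'(w,\cdot)\|>e^t\}$, over the basis elements $u,w$. Log-integrability says that $\int_0^\infty\tau<\infty$. In particular $\tau(t)=o(1/t)$. The cocycle identity gives
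\begin{equation}\label{E:tail}
\mu\{\|c(a,\cdot)\|>C\|a\|e^t\}\le C\|a\|\tau(t).
\end{equation}
Put $\len a=(d+1)\log(2+\|a\|)$. Integrating \eqref{E:tail} over $t\ge t_0$, with $t_0$ arbitrarily large, shows that $\int\len c(a,x)\,d\mu=o(\|a\|)$ as $a\to\infty$. The same statements hold for $c'$. Since $e^{-\len}$ is summable on each of our lattices,
\begin{equation}\label{E:kraft}
\text{at most $C^Ne^L$ sequences of $N$ lattice vectors have total $\len$ at most $L$.}
\end{equation}

Let $K$ be a large parameter; constants $C$ will not depend on it. By Lusin's theorem there is a compact set $E$, of measure as close to $1$ as we wish, on which the two topologies agree. Given $K$ and $E$, choose $K_1$ so that $E$ meets each $\beta$-box of shape $K_1\one$ inside a single $\alpha$-box of shape $3K\one$, and vice versa.

In general, raising the shape of a box from $b$ to $b+Ke_0$ takes $Ce^K$ boxes. The next lemma says when this can be done more cheaply.

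\begin{lem}\label{L:step}
Let $P$ be an $\alpha$-box of shape $b$ and $Q$ a $\beta$-box of shape $b'$. Suppose that $a\in U$ and $w\in V$ satisfy
\[|a_0-b_0|\le2K,\qquad a_j\le b_j-K\quad(j\ge1),\qquad w+K_1\one\le b'.\]
Then $\{x\in P\cap Q:\alpha^ax=\beta^wx\in E\}$ is covered by $C$ $\alpha$-boxes of shape $b+Ke_0$. The same holds with the actions interchanged.
\end{lem}

\begin{proof}
The box $\beta^wQ$ has shape at least $K_1\one$. So our set lies in one $\alpha$-box of shape $b''=a+3K\one$. We have $\Sigma(b\wedge b'')\ge-2K+dK\ge0$ and $b\vee b''\ge b+Ke_0$. Apply Lemma \ref{L:boxes}(iv).
\end{proof}

Let $\vv=(1,-1/d,\dots,-1/d)$. A \emph{ray} in $U$ is a finite sequence $a^k=[y+kK\vv]_U$, and rays in $V$ are defined likewise. The increments of rays lie in sets $I_K\subseteq U$ and $I'_K\subseteq V$ of at most $C$ vectors near $K\vv$. Put
\[\Lambda_K(x)=\sum_{u\in I_K}\len c(u,x)+\sum_{w\in I'_K}\len c'(w,x),\qquad\text{so that}\quad\int\Lambda_K\,d\mu=o(K).\]
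The \emph{weight} at $x$ of a ray in $U$ is $\sum_k\Lambda_K(\alpha^{a^k}x)$; for a ray in $V$ we use $\beta$. There are at most $C^N$ rays with $N$ terms and a given first term. By \eqref{E:kraft}, once the ray and one value $c(a^k,x)$ are given, a weight bound $L$ leaves at most $C^Ne^L$ possibilities for all the values $c(a^k,x)$.

\begin{lem}\label{L:decode}
Let $(b,b',\Omega)$ run through a sequence with $\Omega\subseteq X$, $r=\Sigma b'\to\infty$ and $\log(2+\|b\|)=o(r)$. Suppose that for every fixed $K_1$,
\[r^{-d}\sum_{w\in V\cap\Delta(b')}\mu\{x\in\Omega:c'(w,x)+K_1\one\not\le b\}\to0.\]
After removing from $\Omega$ a set of measure $o(1)$, its intersection with any $\alpha$-box of shape $b$ is covered by $e^{o(r)}$ $\beta$-boxes of shape $b'$.
\end{lem}

\begin{proof}
Fix $0<\eta<1/4$. Choose $y$ uniformly in
\[\{b'-re_0+t\vv+z:\ \eta r\le t<\eta r+K,\ z\in B_{\eta r/2d},\ z_0=0\},\]
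and consider the ray $w^k=[y+kK\vv]_V$ for $0\le k<N=\lfloor(1-2\eta)r/K\rfloor$. For large $r$ it lies in $\Delta(b')$, and $w^k_j\le b'_j-K$ for $j\ge1$. If $k$ is also uniform, the law of $w^k$ is at most $C_\eta$ times the uniform law on $V\cap\Delta(b')$, where $C_\eta$ does not depend on $K$.

Call $k$ exceptional if $\beta^{w^k}x\notin E$ or $c'(w^k,x)+K_1\one\not\le b$. Take $K$ large and $\mu(E)$ close to $1$, in terms of $\eta$. By the mean ergodic theorem, the hypothesis and Markov's inequality, every $x\in\Omega$ outside a set of measure $o(1)$ has such a ray with weight at most $\eta r$ and at most $\eta N$ exceptional indices. At a nonexceptional index $\|c'(w^k,x)\|\le d\|b\|$. So the ray, the cocycle values on it and the exceptional indices have at most $C^Ne^{\eta r+o(r)}$ possibilities.

Fix these data and an $\alpha$-box of shape $b$. Cover $X$ by $Ce^{\eta r}$ $\beta$-boxes of shape $b'-(1-\eta)re_0$, and raise the shape by $Ke_0$ for each $k$ in turn. By Lemma \ref{L:step}, the number of boxes needed grows by a factor $C$ at a nonexceptional index. It grows by a factor $Ce^K$ at an exceptional one. A last factor $Ce^{\eta r+K}$ brings the shape to $b'$. For $K$ large, the total over all data is at most $e^{6\eta r}$. Now let $\eta\to0$ slowly.
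\end{proof}

\section{Proof of the first reduction: simplices go to simplices}\label{S:first}

In this section $R\to\infty$, and $\Delta_R=U\cap\Delta(\frac R{d+1}\one)$. ``With high probability'' means for all $x$ outside a set of measure $o(1)$. Since $\tau(t)=o(1/t)$, we can choose integers $T_0,\ell$, depending on $R$, with
\[\log R=o(T_0),\qquad T_0=o(\ell),\qquad \ell\le\log^2R,\qquad \ell\,\tau(\tfrac13\log R)\to0.\]
Put $T_k=2^kT_0$. For the same reason we can choose $k_1$ with
\[\sqrt R\le T_{k_1}=o(R),\qquad R\,\tau(T_{k_1}/3)\to0.\]
We study the rescaled cocycle $\phi(u)=[c(u,x)/\ell]_\A$.

Choose a constant $C_1$ so that $\|a-\phi(u)\|\le1$ implies $c(u,x)+C_1\ell\one\ge\ell a+\frac\ell{d+1}\one$. By \eqref{E:tail} for $c'$, with $t=\frac13\log R$, Lemma \ref{L:decode} applies to $b=\sqrt R\,\one$ and $b'=C_1\ell\one$. It gives a set $E_R$ of measure $1-o(1)$ whose intersection with any $\alpha$-box of shape $\sqrt R\,\one$ is covered by $e^{o(\ell)}$ $\beta$-boxes of shape $C_1\ell\one$. Let
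\[F(x)=\{a\in\A:\|a-\phi(u)\|\le1\text{ for some }u\in\Delta_R\text{ with }\alpha^ux\in E_R\}.\]
For finite $S\subseteq\A$, let $\cost S$ be the least total $\len$ of the edge vectors of a spanning tree on $S\cup\{0\}$.

\begin{lem}\label{L:upper}
Fix $0<\eps<1$. With high probability, $F(x)$ contains no free set $S$ with $\ell|S|\ge(1+\eps)R$ and $\cost S\le\eps\ell|S|/4$.
\end{lem}

\begin{proof}
Suppose $x$ admits such an $S$, and let $m=|S|\le CR^d$. For each $a\in S$ choose $u$ as in the definition of $F(x)$. By \eqref{E:kraft}, there are at most $(m+1)^mC^me^{\eps\ell m/4}$ choices of $S$. Given $S$, the points $u$ and the values $c(u,x)$ have at most $R^{Cm}=e^{o(\ell)m}$ possibilities. Cover $X$ by $e^{R+o(R)}$ $\alpha$-boxes of shape $(\frac R{d+1}+\sqrt R)\one$, and specify one containing $x$.

With all this given, each $\alpha^ux$ lies in $E_R$ and in a known $\alpha$-box of shape $\sqrt R\,\one$. So $x$ lies in one of $e^{o(\ell)m}$ intersections of $\beta$-boxes as in Lemma \ref{L:free}. Each has measure at most $e^{-(1-o(1))\ell m}$. Since $R\le(1-\eps/2)\ell m$, the total measure is at most $e^{-(\eps/4-o(1))\ell m}$. Sum over $m\ge R/\ell$.
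\end{proof}

The set $\phi(\Delta_R)$ could be scattered over nearly exponential distances, so a typical subset could have large cost. We therefore organize it into clusters. By a \emph{cube} we mean a subset of $\A$ obtained by restricting the coordinates $1,\dots,d$ to intervals of equal length.

\begin{lem}\label{L:clusters}
With high probability there are a set $D\subseteq\Delta_R$, with $|D|=(1-o(1))|\Delta_R|$ and $\alpha^ux\in E_R$ for $u\in D$, and nested grids of cubes of levels $0,\dots,k_1$, with sides at most $4^{T_k}$ at level $k$, having the following properties. Call a nonempty set $D\cap\phi^{-1}(\text{cube})$ a \emph{cluster}, and let $G_k(u)$ be the cluster of level $k$ containing $u$.
\begin{enumerate}[(i)]
\item $\phi(D)\cup\{0\}$ lies in one cube of level $k_1$.
\item For each cluster $G$, the coordinates $1,\dots,d$ on the hull of $\phi(G)$ are at least their minimum values on the cube of $G$.
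\item $\ell\,|G_0(u)|^{-1/d}+\sum_{k=0}^{k_1}T_k|G_k(u)|^{-1/d}=o(1)$, uniformly in $u\in D$.
\end{enumerate}
\end{lem}

\begin{proof}
Translate the dyadic grids by a uniformly random vector modulo $4^{T_{k_1}}$. Independently choose integers $t_k$ uniformly in $[T_k,2T_k)$, and use cubes of side $2^{t_k}$ at level $k$. We delete points from $\Delta_R$, starting with those for which $\alpha^ux\notin E_R$. It suffices to show that the expected proportion deleted, over $x$ and these choices, is $o(1)$.

If $u,u'$ differ by a basis element, then $\phi(u),\phi(u')$ lie in different cubes of level $k$ with probability at most $\pi_k=\tau(T_k/3)+Ce^{-T_k/3}$. Our choices and the integrability of $\tau$ give
\[R\pi_{k_1}\to0,\qquad\ell\pi_0\to0,\qquad\sum_kT_k\pi_k\to0.\]
Each $u\in\Delta_R$ is joined to $0$ by at most $CR$ such steps. So (i) holds after deleting an expected proportion $o(1)$.

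For (ii), choose an integer $s\to\infty$ with $s\log R=o(T_0)$, and put $s_k=s+k$. Give $\Delta_R$ the uniform measure, and let $\mathcal D_t$ be the pullback under $\phi$ of the grid of side $2^t$. In each cube of level $k$, keep only the heaviest dyadic subcube of side $2^{t_k-s_k}$. The proportion lost is at most the conditional Shannon entropy $H(\mathcal D_{t_k-s_k}\mid\mathcal D_{t_k})$. By telescoping, its mean over $t_k$ is at most $s_k\log|\Delta_R|/T_k$.

Also delete the points whose image is within $2d\cdot2^{t_k-s_k}$ of a lower face of its cube. Their expected proportion is at most $C2^{-s_k}$. The sum of these losses over $k$ is $o(1)$. The hull of the remaining image in a cube has size at most $2d\cdot2^{t_k-s_k}$, which proves (ii).

For (iii), put $\omega_0=\ell+T_0$ and $\omega_k=T_k$ for $k\ge1$, and consider
\[\mathcal E(D)=\sum_{k=0}^{k_1}\omega_k\sum_{G\text{ of level }k}|G|^{1-1/d}.\]
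This is increasing in $D$. By the isoperimetric inequality in $U\cong\Z^d$, at least $|G|^{1-1/d}$ edges leave $G$. So the expectation of $\mathcal E(\Delta_R)$ is at most $C\sum_k\omega_k(R^d\pi_k+R^{d-1})$. Write this bound as $\eta^2R^d$, where $\eta\to0$.

As long as some $u\in D$ has $\sum_k\omega_k|G_k(u)|^{-1/d}>\eta$, delete it. By concavity, each deletion lowers $\mathcal E$ by at least $\eta/2$. So the expected number of deletions is at most $2\eta R^d$. Properties (i) and (ii) pass to subsets.
\end{proof}

\begin{prop}\label{P:simplex}
We have $\covol U=\covol V$. With high probability, $c(\cdot,x)$ maps all but $o(R^d)$ points of $\Delta_R$ into a simplex of size $R+o(R)$.
\end{prop}

\begin{proof}
Take $D$ as in Lemma \ref{L:clusters}. For a cluster $G$, let $m(G)$ be the cardinality of its largest cluster of level $0$. We construct free sets $S_G\subseteq\phi(G)$ with
\begin{equation}\label{E:gain}
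|S_G|^d\ge\kappa\Big(|G|+\frac{|G|-m(G)}{2d}\Big),\qquad\kappa=(1-o(1))\,d!\,\ell^{-d}\covol V,
\end{equation}
where $\kappa$ is the same for all clusters.

Suppose $G$ has level $0$. The fibers of $\phi$ have $(1+o(1))\ell^d/\covol V$ points. So $|\phi(G)|\to\infty$ uniformly, by Lemma \ref{L:clusters}(iii). By Lemma \ref{L:records}(i), a longest record sequence in $\phi(G)$ satisfies \eqref{E:gain}.

At a higher level, index the children of $G$ by the positions in $\Z^d$ of their cubes. Give each child the weight whose $d$th power is the right side of \eqref{E:gain} for that child. Let $S_G$ be the union of the sets $S_{G'}$ along a record sequence of children of greatest weight. It is free by Lemma \ref{L:clusters}(ii). If $G^*$ is a child of greatest weight, Lemma \ref{L:records}(ii) gives
\[\kappa^{-1}|S_G|^d\ge|G|+\frac{|G^*|-m(G^*)}{2d}+\frac{|G|-|G^*|}{2d}.\]
This implies \eqref{E:gain}.

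Let $S=S_D$, and choose a representative in $S_G$ for each cluster $G$ used in $S$. Join each point of $S$ to its representative of level $0$, each representative to that of the parent cluster, and the top representative to $0$. The edge from a representative of level $k$ has $\len$ at most $CT_k$. We share this amount among the points of $S_G$, of which there are at least $|G|^{1/d}/(C\ell)$. Lemma \ref{L:clusters}(iii) then gives
\[\cost S\le CT_0|S|+C\ell|S|\max_{u\in D}\sum_kT_k|G_k(u)|^{-1/d}=o(\ell|S|).\]
By Lemma \ref{L:upper}, $\ell|S|\le(1+o(1))R$ with high probability. Since $|D|=(1+o(1))R^d/(d!\covol U)$, inequality \eqref{E:gain} yields
\[\frac{\covol V}{\covol U}\Big(1+\frac1{2d}\Big(1-\frac{m(D)}{|D|}\Big)\Big)\le1+o(1).\]
Thus $\covol V\le\covol U$. By symmetry the covolumes are equal. It follows that a single cluster $G$ of level $0$ contains all but $o(R^d)$ points of $\Delta_R$.

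Let $F=\phi(G)$ and $F^+=F+(\A\cap B_1)\subseteq F(x)$. Every $S\subseteq F^+$ has cost at most $CT_0|S|+CT_{k_1}$. Hence Lemma \ref{L:upper} gives $\rec F^+\le(1+o(1))R/\ell$. Also $|F|\ge(1-o(1))(R/\ell)^d/d!$. By Lemma \ref{L:stable}, all but $o((R/\ell)^d)$ points of $F$ lie in a simplex of size $(1+o(1))R/\ell$. Rescaling finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:first}]
Fix $\eps>0$, let $a\to\infty$ in $U$, and take $R=(1+\eps)h(a)$. The proportion of $u\in\Delta_R$ with $u+a\in\Delta_R$ is bounded below. Two points in a simplex have $h$-distance at most its size. So Proposition \ref{P:simplex} and invariance of $\mu$ give
\begin{equation}\label{E:lip}
\mu\{h(c(a,\cdot))>(1+2\eps)h(a)\}\to0.
\end{equation}

Put $g_R(y)=c([Ry]_U,x)/R$, and fix a countable dense set $\mathcal Y\subseteq\HH$ containing $0$. Along a suitable sequence of $R$, almost every $x$ satisfies the conclusion of Proposition \ref{P:simplex} and, by \eqref{E:lip},
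\[\limsup h(g_R(y)-g_R(y'))\le h(y-y')\]
for all $y'\in\mathcal Y$, both for all $y\in\mathcal Y$ and for almost all $y\in\HH$. Fix such an $x$. Any subsequence of $(g_R)$ has a further subsequence that converges on $\mathcal Y$. It then converges almost everywhere to a map $g$ that fixes $0$ and is $1$-Lipschitz for $h$.

The covolumes agree and $c(\cdot,x)$ is injective. So Fatou's lemma gives $\vol g^{-1}(O)\le\vol O$ for every open $h$-ball $O$. If $O$ has center $g(y)$, the open set $g^{-1}(O)$ contains the ball of the same radius about $y$, and must therefore equal it. Thus $g$ is an isometry. It maps each closed ball about $0$ onto itself by compactness, and is linear by the Mazur--Ulam theorem. By Proposition \ref{P:simplex} it maps $\Delta(\one)$ into a translate of itself, and hence onto that translate. It follows that $g$ is a permutation of the coordinates.

Along our sequence, therefore, the distance from $g_R$ to the finite set of permutations tends to zero for almost every $x$, in a metric for local convergence in measure. Along a further subsequence, one fixed permutation is within $o(1)$ of $g_R$ on a set of measure at least $1/(2(d+1)!)$. Reorder the places of $\beta$ to make it the identity.
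\end{proof}

\section{Proof of the second reduction: from sublinear to bounded error}\label{S:second}

Let $r,\delta_r,\Omega_r$ be as in Theorem \ref{T:first}. Since the covolumes agree, counting points shows that on $\Omega_r$ we also have $\|c'(w,x)-w\|\le\delta_rr$ for all but $o(r^d)$ points $w\in V$ in any fixed multiple of $B_r$.

Let $C_0$ bound $\|[y]_U-[y']_U-(y-y')\|$. An \emph{$i$-shift} is an element $s\in U\cap B_{3r}$ with $|s_i|\le C_0$.

\begin{prop}\label{P:walls}
For each $\eps>0$ there is $K_2\ge1$ such that the following holds for all $x\in\Omega_r$ outside a set of measure $o(1)$. For every $i$, every $i$-shift $s$, every $\theta\in[\frac12,2]$ and every $t\in\R$, the function $\Psi(a)=c_i(a,x)-\theta a_i$ satisfies
\[|\{a\in U\cap B_{2r}:\Psi(a+s)\le t<\Psi(a)\}|\le|\{a\in U\cap B_{5r}:t<\Psi(a)<t+2K_2\}|+\eps r^d.\]
\end{prop}

\begin{proof}
By symmetry assume $i=0$. It suffices to obtain the error $C\eps r^d$. Choose $K$ large with $1+\int\Lambda_K\,d\mu\le\eps K$. Then choose $E,K_1$ as in Section \ref{S:boxes}, with $\mu(E)>1-\eps$. Put
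\[K_2=2K_1+4K,\qquad N=\lfloor3r/K\rfloor,\qquad b(\lambda)=(\lambda,10r,\dots,10r),\]
\[\Pi=\{\lambda\vv+z:|\lambda|\le3r,\ z\in B_{3r},\ z_0=0\}.\]
Thus $B_{2r}\subseteq\Pi\subseteq B_{5r}$. Apply Lemma \ref{L:decode} with $b=b'=b(-NK)$. After discarding measure $o(1)$, we can cover $\Omega_r$ by $e^{\Sigma b(-NK)+o(r)}$ intersections of an $\alpha$-box and a $\beta$-box, both of shape $b(-NK)$.

\emph{Step 1: an upper bound for the number of cheap steps.} We raise both shapes to $b(NK)$. For $-N\le k<N$, the $k$th $\alpha$-step raises the $\alpha$-shape from $b(kK)$ to $b((k+1)K)$. Define $\beta$-steps likewise. A \emph{schedule} consists of an interleaving of these two sequences of steps, a $0$-shift $s$, and a point $y\in\Pi$ with $0\le y_0<K$. It has three rays,
\[a^k=[y+kK\vv]_U,\qquad a^k+s,\qquad w^k=[y+kK\vv]_V.\]
Let $L$ be their total weight at $x$.

The $k$th $\alpha$-step is \emph{cheap} if, for $a=a^k$ or $a=a^k+s$, we have $\alpha^ax\in E$ and $c(a,x)+K_1\one$ is at most the current $\beta$-shape. The $k$th $\beta$-step is cheap if $\beta^{w^k}x\in E$ and $c'(w^k,x)+K_1\one$ is at most the current $\alpha$-shape. Let $J$ be the number of cheap steps.

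Fix $J$ and $\lceil L\rceil$. Record the rays, the interleaving, the cheap steps, the points witnessing them, and the cocycle values at those points. Such a value has norm at most $10dr$, so these data have at most $r^CC^Ne^L$ possibilities. Given the data, Lemma \ref{L:step} shows that a cheap step multiplies the number of pairs of boxes by at most $C$. Any other step multiplies it by at most $Ce^K$. The final boxes have measure at most $Ce^{-\Sigma b(-NK)-2NK}$. So the points admitting a schedule with these values of $J$ and $\lceil L\rceil$ lie in a set of measure at most
\[\exp\big(K(2N-J)+L+CN+o(r)\big).\]
Sum over $J$ and $\lceil L\rceil$, and increase $C$. Outside a set of measure $o(1)$, \emph{every} schedule satisfies
\begin{equation}\label{E:cheap}
J\le2N+(L+CN)/K.
\end{equation}

By the mean ergodic theorem we may also assume, for both actions, that the average over $B_{9r}$ of $\Lambda_K$ is at most $\eps K$, and that of $1_{X\setminus E}$ is at most $2\eps$. Choose $y$ uniformly. For every shift and every interleaving, \eqref{E:cheap} gives
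\begin{equation}\label{E:mean}
\mathbb E_y\,J/(2N)\le1+C\eps.
\end{equation}

\emph{Step 2: choice of the interleaving.} Put $t'=t+K_2$. Perform the $k$th $\alpha$-step at time $\theta kK+t'$ and the $k$th $\beta$-step at time $kK$, breaking ties arbitrarily. At the $k$th $\alpha$-step, the zeroth coordinate of the $\beta$-shape is at least $\min(\theta kK+t',NK)$. At the $k$th $\beta$-step, that of the $\alpha$-shape is at least $\min((kK-t')/\theta,NK)$.

Let $a$ be $a^k$ or $a^k+s$. If $\Psi(a)\le t$, then $c_0(a,x)+K_1\le\theta kK+t'$. So the step is cheap, provided that $\alpha^ax\in E$, $\|c(a,x)-a\|\le\delta_rr$ and $a_0\le NK-\delta_rr-K_1$. For uniform $y$ and $k$, these provisos fail with probability at most $C\eps+o(1)$, uniformly in $s$.

Similarly, let $a=c'(w^k,x)$. If $\Psi(a)=w^k_0-\theta a_0\ge t+2K_2$, then $a_0+K_1\le(kK-t')/\theta$. So the $k$th $\beta$-step is cheap, under the corresponding provisos.

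The laws of both $a^k$ and $c'(w^k,x)$ are within $o(1)$ in total variation of the uniform law $\mathbb P$ on $U\cap\Pi$. Therefore \eqref{E:mean} gives
\[\mathbb P\big(\Psi(a)\le t\text{ or }\Psi(a+s)\le t\big)+\mathbb P\big(\Psi(a)\ge t+2K_2\big)\le1+C\eps.\]
Equivalently, $\mathbb P(\Psi(a+s)\le t<\Psi(a))\le\mathbb P(t<\Psi(a)<t+2K_2)+C\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:second}]
For $z$ uniform in $B_1$, each coordinate $z_i$ has density bounded above and below on $[-1,1]$. Since $d\ge2$, each pair of distinct coordinates has bounded density. Fix a small $\delta>0$, depending only on $d$. Let $\sigma_r(x)$ be the infimum of those $\sigma$ for which there are $\theta\in\R$ and $y\in\HH$ with
\[\|c([rz]_U,x)-\theta[rz]_U-y\|\le\sigma\quad\text{for all $z\in B_1$ outside a set of volume $\delta$.}\]
It suffices to find $M$ with $\mu\{x\in\Omega_r:\sigma_r(x)\ge M\}\to0$.

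Suppose there is none. Then we can choose a sequence of triples $(\eps,r,x)$, with $\eps\to0$, $r\to\infty$ and $x\in\Omega_r$, for which the conclusion of Proposition \ref{P:walls} holds and $\sigma=\sigma_r(x)$ satisfies $\sigma/K_2\to\infty$. All limits below are along this sequence. Theorem \ref{T:first} gives $\sigma=o(r)$. Choose $\theta,y$ giving error at most $2\sigma$. Comparison with Theorem \ref{T:first} shows that $\theta\to1$. Define
\[f(z)=\frac{c([rz]_U,x)-\theta[rz]_U-y}{2\sigma}\in\HH,\]
and let $\bar f_i$ be the truncation of $f_i$ to $[-d-1,d+1]$.

Integrate the inequality of Proposition \ref{P:walls} over $|t-y_i|\le2\sigma(d+1)$, and divide by $2\sigma r^d$. The right side becomes at most $C(K_2/\sigma+\eps)$, which tends to zero. If $v\in B_2$ and $v_i=0$, then $[r(z+v)]_U-[rz]_U$ takes boundedly many values, all of them $i$-shifts. Using both $v$ and $-v$, we get
\[\sup_{v\in B_2,\ v_i=0}\ \int_{B_1\cap(B_1-v)}|\bar f_i(z)-\bar f_i(z+v)|\,dz\to0.\]
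Let $g_i(t)$ be the average of $\bar f_i$ over the section $z_i=t$. Then $\bar f_i(z)-g_i(z_i)\to0$ in $L^1(B_1)$.

We claim that the truncation is negligible. Let
\[A_i=\{|g_i|>d+\tfrac12\},\qquad A'_j=\{|g_j|>1+\tfrac1{4d}\}.\]
Since $\|f\|\le1$ outside volume $\delta$, the set $A'_j$ has length at most $C\delta+o(1)$. Since $\sum_jf_j=0$, outside volume $o(1)$ the condition $z_i\in A_i$ forces $z_j\in A'_j$ for some $j\ne i$. The density bounds give $|A_i|\le C\delta|A_i|+o(1)$. For $\delta$ small this implies $|A_i|\to0$. So $f=\bar f$ outside volume $o(1)$, as claimed.

It follows that $\sum_ig_i(z_i)\to0$ in $L^2(B_1)$. Pass to a subsequence along which $g_i\to g_i^\infty$ weak$^*$ in $L^\infty[-1,1]$. Then $\sum_ig_i^\infty(z_i)=0$. The functions $(g_i-g_i^\infty)(z_i)$ are asymptotically orthogonal, because pairs of coordinates have bounded density. Their sum tends to zero in $L^2$, and hence so does each of them.

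Differentiate $\sum_ig_i^\infty(z_i)=0$, in the sense of distributions, along $e_i-e_j$ and $e_i-e_k$ with $i,j,k$ distinct. This shows that the $g_i^\infty$ are affine. A single differentiation shows that they have a common slope $\theta'$. Thus $f(z)\to\theta'z+y'$ in measure, for some $y'\in\HH$. The parameters $\theta+2\sigma\theta'/r$ and $y+2\sigma y'$ now give error $o(\sigma)$ outside volume $o(1)$. This contradicts the definition of $\sigma$.
\end{proof}

\appendix

\section{Isoperimetry for record sequences}\label{A:records}

A \emph{layer} of a finite set, in a given coordinate, is a nonempty level set of that coordinate.

\begin{lem}\label{L:records}
Let $F\subseteq\Z^n$ be finite and nonempty.
\begin{enumerate}[(i)]
\item Suppose $\rec F\le k$. Then $F$ has at most $k$ layers in each coordinate, and removing the top $j$ of them leaves a set with $\rec\le k-j$. Moreover $|F|\le\binom{k+n-1}{n}$.
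\item Let $n\ge2$, and give the points of $F$ positive weights $g_a$. Let $W$ be the greatest total weight of a record sequence, and put $Z=\sum_ag_a^n$ and $g=\max_ag_a$. Then $W^n\ge Z+(Z-g^n)/(2n)$.
\end{enumerate}
\end{lem}

Forgetting the zeroth coordinate embeds $\A$ in $\Z^d$ without increasing $\rec$. So the cardinality bound in (i) holds for subsets of $\A$ with $n=d$, and with $n=d-j$ if $j$ coordinates are constant.

\begin{proof}
A record sequence lying below $j$ layers can be extended by one arbitrary point from each of them, in increasing order. This gives the first assertions of (i). Induction on $n$ then gives $|F|\le\sum_{j=0}^{k-1}\binom{k-j+n-2}{n-1}=\binom{k+n-1}n$.

For (ii) we also prove $Z\le W^n$ by induction; it is an equality when $n=1$. Let $m_j$ be the greatest weight in the $j$th layer from the top, and put $M_j=m_1+\dots+m_j\le W$. Record sequences within that layer have weight at most $W-M_{j-1}$. So by induction,
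\[Z\le\sum_jm_j(W-M_{j-1})^{n-1}\le W^{n-2}\Big(\frac{W^2}2+\frac12\sum_jm_j^2\Big)\le\frac{W^n+W^{n-1}g}2.\]
Since $W^{n-1}g\le((n-1)W^n+g^n)/n$, we get $Z\le W^n-(W^n-g^n)/(2n)$. This implies both $Z\le W^n$ and (ii).
\end{proof}

For $\Gamma\subseteq A\times B$, write $A+_\Gamma B=\{a+b:(a,b)\in\Gamma\}$.

\begin{thm}[{\cite[Theorem 1.1]{SX}}]\label{T:SX}
Let $\eps>0$, and let $A,B\subseteq\Z$ satisfy $|A|=|B|=n\ge\max(3,2\eps^{-1/2})$. Let $\Gamma\subseteq A\times B$ satisfy $|\Gamma|\ge(1-\eps)n^2$ and $|A+_\Gamma B|<(\frac{3+\sqrt5}2-11\sqrt\eps)n$. Then there are arithmetic progressions $P,Q$ with the same common difference, each with at most $|A+_\Gamma B|-(1-5\sqrt\eps)n$ terms, such that $|A\cap P|,|B\cap Q|\ge(1-\sqrt\eps)n$.
\end{thm}

\begin{lem}\label{L:stable}
Let $d\ge2$ and $k\to\infty$. Suppose $F\subseteq\A$ satisfies $|F|\ge(1-o(1))k^d/d!$, and that $F^+=F+(\A\cap B_1)$ satisfies $\rec F^+\le k$. Then all but $o(k^d)$ points of $F$ lie in a simplex of size $k+o(k)$.
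\end{lem}

\begin{proof}
Let $A_i$ be the set of $i$th coordinates of points of $F$, so that $|A_i|\le k$. We first show that $A_i$ differs in $o(k)$ elements from an interval of $k$ integers. By symmetry take $i=0$.

By Lemma \ref{L:records}(i), the $j$th layer from the top has at most $(k-j+d)^{d-1}/(d-1)!$ points. These bounds sum to $(1+o(1))k^d/d!$. So some layer has $(1-o(1))k^{d-1}/(d-1)!$ points. Iterating, we can fix the coordinates $3,\dots,d$ to obtain a slice $F'$ with $(1-o(1))k^2/2$ points; if $d=2$, take $F'=F$. By the same bounds, $F'$ has $(1-o(1))k$ layers in each of the coordinates $0,1,2$.

Let $n=\lfloor k/2\rfloor$, and let $A,B$ be the sets of the $n$ largest first and second coordinates in $F'$. At most $(1+o(1))k^2/8$ points of $F'$ have $a_1\notin A$, and likewise for $a_2\notin B$. So
\[\Gamma=\{(a_1,a_2):a\in F'\}\cap(A\times B)\]
has $(1-o(1))n^2$ elements. A translate of $-(A+_\Gamma B)$ lies in $A_0$, so $|A+_\Gamma B|\le2n+1$.

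Theorem \ref{T:SX} gives progressions $P,Q$ with $(1+o(1))n$ terms, such that $\Gamma$ contains all but $o(n^2)$ elements of $P\times Q$. Hence $A+_\Gamma B$ contains all but $o(k)$ terms of the progression $P+Q$. Thus $A_0$ differs in $o(k)$ elements from a progression with $k$ terms. The common difference is $1$, because $|A_0+\{0,1\}|\le\rec F^+\le k$.

Let $b_i$ be the largest element of the interval approximating $A_i$. Let $u_i(a)$ be the number of elements of $A_i$ greater than $a_i$. Each layer has $O(k^{d-1})$ points. So all but $o(k^d)$ points $a\in F$ satisfy
\[0\le b_i-a_i=u_i(a)+o(k)\qquad(0\le i\le d).\]
These points lie in $\Delta(b)$, and for each of them $\Sigma b=\sum_iu_i(a)+o(k)$. Finally, Lemma \ref{L:records}(i) gives
\[\sum_{a\in F}u_i(a)\le\sum_{j=1}^{k-1}\binom{k-j+d-1}{d}=(1+o(1))\frac{k^{d+1}}{(d+1)!}.\]
So the average of each $u_i$ over these points is at most $(1+o(1))k/(d+1)$, and $\Sigma b\le k+o(k)$.
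\end{proof}

\end{document}
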